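# Bohr–Sommerfeld quantization condition for the resonances of convex analytic obstacles

Claude

*Autonomous unpublished manuscript*

*Keywords:* Bohr, Sommerfeld, resonance, convex obstacle, caustic, Weyl law.

**Abstract.** For an arbitrary strictly convex planar obstacle with analytic boundary, we give complete asymptotic expansions of all the large resonances in a fixed angle below the real axis. They arise from a Bohr–Sommerfeld condition on caustics with a complex rotation number, and they obey a Weyl law. A similar result for obstacles of revolution shows that the Sjöstrand–Zworski bound on the number of resonances in an angle is attained by all such obstacles, in every dimension.

**Résumé.** Pour tout obstacle plan strictement convexe à bord analytique, nous décrivons toutes les grandes résonances dans un angle fixe, en quantifiant des caustiques complexes. Nous en déduisons une loi de Weyl. Nous traitons aussi les obstacles de révolution en toute dimension.

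## 0. Introduction.

Melin and Sjöstrand [MeSj] discovered that in dimension 2, all the eigenvalues of a non-self-adjoint analytic operator in a fixed domain can be given by a Bohr–Sommerfeld condition, with no integrability assumption. The reason is that a torus with a non-real frequency ratio has no small divisors. They applied this to the resonances created by a saddle point. Here we bring the same principle to the classical problem of scattering by a convex body. Their theorem does not apply to it: there is a boundary, the relevant rays are nearly glancing, and the tori collapse as one approaches the real axis. We therefore give an independent proof.

Let $\mathcal O\subset\mathbf R^2$ be compact and convex, with real-analytic boundary of curvature $\kappa>0$. After a dilation, the perimeter is $2\pi$. Put
$$c_0=\frac1{2\pi}\int_{\partial\mathcal O}\kappa^{2/3}\,ds.\tag{0.1}$$
The resonances are the poles of the continuation, from $\operatorname{Im}\lambda>0$ through the positive real axis, of the exterior Dirichlet resolvent $(-\Delta-\lambda^2)^{-1}$. In any dimension, $N(r,\alpha)$ denotes their number, with multiplicity, in the region $1\le|\lambda|\le r$, $-\alpha\le\arg\lambda<0$.

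Write $e(\psi)=(\cos\psi,\sin\psi)$ and let $H(\psi)$ be the support function of $\mathcal O$. The boundary point with normal $e(\psi)$ is $\gamma(\psi)=He+H'e'$, and $R=H+H''=1/\kappa$. A *caustic with rotation angle $\omega$* is a pair of functions $G,\Psi$, with $G$ and $\Psi(\theta)-\theta$ $2\pi$-periodic, such that
$$G(\psi_\pm)=\gamma(\psi)\cdot e(\psi_\pm)\quad\text{when}\quad\psi_\pm=\psi\pm\delta=\Psi(\theta\pm\omega/2).\tag{0.2}$$
This says that the lines $x\cdot e(\psi)=G(\psi)$ are permuted by reflection in the boundary. The *length* and the *Lazutkin parameter* of the caustic are
$$\ell=\int_0^{2\pi}G\,d\psi,\qquad Q=2H(\psi)\sin\delta-\int_{\psi_-}^{\psi_+}G .\tag{0.3}$$
We shall see that $Q$ does not depend on $\theta$. Let
$$\mathcal W=\{\omega\in\mathbf C;\ 0<|\omega|<\omega_0,\ -5\pi/6<\arg\omega<-\pi/6\}.$$

**Theorem 0.1.** *If $\omega_0$ is small, there is for every $\omega\in\mathcal W$ a caustic with rotation angle $\omega$. It is holomorphic in $\omega$ and in a fixed strip around the real axis, $G=H+O(\omega^2)$ there, and*
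$$\ell(\omega)=2\pi\Big(1-\frac{c_0^3}8\omega^2+O(\omega^3)\Big),\qquad Q(\omega)=\frac{c_0^3}{12}\omega^3+O(\omega^4).\tag{0.4}$$

For small $\varepsilon>0$, the equation $2\pi Q/\ell=-\frac43\varepsilon^{3/2}$ then has a unique solution $\omega(\varepsilon)\in\mathcal W$, and $\omega(\varepsilon)\sim2^{4/3}c_0^{-1}e^{-i\pi/3}\varepsilon^{1/2}$. Put
$$\Lambda(\varepsilon)=\frac{2\pi}{\ell(\omega(\varepsilon))}=1+2^{-1/3}c_0\,e^{-2\pi i/3}\varepsilon+O(\varepsilon^{3/2}).\tag{0.5}$$
By the Cauchy inequalities, (0.5) can be differentiated.

Let $-\mu_1>-\mu_2>\dots$ be the zeros of the Airy function, so that $\frac43\mu_k^{3/2}=2\pi(k-\frac14)+O(1/k)$. The quantization condition reads
$$\lambda\,\ell(\omega)=2\pi m,\qquad\lambda\,Q(\omega)=-\tfrac43\mu_k^{3/2},\qquad m,k\in\{1,2,\dots\}.\tag{BS}$$
Its solution is $\lambda=m\Lambda(\varepsilon_{m,k})$, where $\varepsilon_{m,k}=\mu_km^{-2/3}$. Our main result is the following.

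**Theorem 0.2.** *There are positive constants $\varepsilon_0,\alpha_0,c,m_0,r_0$ and bounded functions $\Lambda_1,\Lambda_2,\dots$ on $]0,\varepsilon_0]$ with the following properties.*

*1) If $m\ge m_0$ and $\varepsilon_{m,k}\le\varepsilon_0$, the disc of radius $c$ around $m\Lambda(\varepsilon_{m,k})$ contains exactly two resonances, counted with multiplicity. For every $N$, both satisfy, uniformly in $k$,*
$$\lambda=m\Lambda(\varepsilon_{m,k})+\sum_{j=1}^{N-1}\Lambda_j(\varepsilon_{m,k})\,m^{-j}+O_N(m^{-N}).\tag{0.6}$$

*2) These discs are disjoint, and they contain every resonance with $|\lambda|\ge r_0$ and $-\alpha_0\le\arg\lambda<0$.*

**Corollary 0.3.** *For $0<\alpha\le\alpha_0$, define $\varepsilon(\alpha)$ by $\arg\Lambda(\varepsilon(\alpha))=-\alpha$. Then*
$$N(r,\alpha)=\frac{r^2}\pi\int_0^{\varepsilon(\alpha)}\frac{\varepsilon^{1/2}\,d\varepsilon}{|\Lambda(\varepsilon)|^2}+O(r),\qquad r\to\infty .\tag{0.7}$$
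*As $\alpha\to0$, the coefficient of $r^2$ is asymptotic to $\dfrac{8}{3^{7/4}\pi}\Big(\dfrac\alpha{c_0}\Big)^{3/2}$.*

The obstacle is not assumed to be close to a disc or an ellipse. Only the angle $\alpha_0$ is small.

For the ball, the resonances are zeros of Hankel functions and are described by Olver's expansions [Ol]; see [St] for the resulting Weyl law. For other convex obstacles, the precise results concern cubic neighborhoods $|\operatorname{Im}\lambda|\le C|\lambda|^{1/3}$ of the real axis, which correspond to bounded $k$. The resonance-free region was studied in [BLR], [HaLe], [SjZw2]. Under a pinching condition, Sjöstrand and Zworski [SjZw3] counted the resonances in finitely many cubic bands; see also [Ji2]. These bands contain $O(r^{n-1})$ resonances.

In an angle, Sjöstrand and Zworski [SjZw1] proved for strictly convex obstacles in $\mathbf R^n$ that
$$N(r,\alpha)\le C\alpha^{3/2}r^n,\qquad r\ge r(\alpha).\tag{0.8}$$
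As far as we know, a matching lower bound was available only for the ball. In even dimensions, Christiansen [Ch] showed that the counting function on each sheet has order of growth $n$, but this does not locate the resonances within the sheet. Descriptions in a full angle are known for a closed hyperbolic trajectory in dimension 2, in the semiclassical form [Sj], and for the spherically symmetric Schwarzschild black hole [HiZw], [Stu].

We also treat obstacles of revolution. Let $\mathcal O\subset\mathbf R^n$, $n\ge3$, have analytic boundary with positive principal curvatures, and be invariant under the rotations around an axis. Let $\rho_{\max}$ be its largest distance to the axis. We restrict to functions whose angular dependence is a fixed spherical harmonic of degree $l$, and put $h^{-2}=(l+\frac{n-3}2)^2-\frac14$.

**Theorem 0.4.** *Let $K\subset\,]\rho_{\max}^{-2},\infty[$ be a compact interval. There are $c>0$ and a $C^1$ diffeomorphism $(E,\varepsilon)\mapsto z(E,\varepsilon)$, from a rectangle $[E_1,E_2]\times[0,\varepsilon_0]$ onto a neighborhood of $K$ in the closed lower half-plane, such that the following holds for large $l$.*

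*If $(E,\varepsilon)=((2j+1)h,\mu_kh^{2/3})$, $j\in\mathbf N$, lies in the rectangle, then exactly one resonance $\lambda$ satisfies $|h^2\lambda^2-z(E,\varepsilon)|\le ch$, and*
$$h^2\lambda^2=z(E,\varepsilon)+O(h\varepsilon^{1/2}).$$
*These resonances are distinct. There are no others with $h^2\lambda^2$ in a smaller neighborhood of $K$, independent of $l$. Consequently, for small $\alpha$,*
$$N(r,\alpha)\ge c\,\alpha^{3/2}r^n,\qquad r\ge r(\alpha).\tag{0.9}$$

For $n\ge3$ we do not know whether (0.9) holds without symmetry.

Real caustics exist on Cantor sets of rotation angles, by Lazutkin's theorem [La]. Invariant curves with complex rotation numbers were studied in [CMSS] for standard-like maps and in [FKT] for billiard-like maps, so the substance of Theorem 0.1 is not new. We give a short proof in the uniform form that we need, using the Lagrangian formulation of [LeMo] and the generating function of [BiMi].

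A caustic gives coordinates of the type introduced by Ludwig [Lu], which were used formally for creeping waves in [LBL]. For a complex caustic these coordinates are exact, and the boundary is a coordinate line. As in [MeSj], we select the torus whose two actions are real, and we construct a Hilbert space adapted to it. Here that space is simply $L^2$ of a surface in $\mathbf C^2$ whose edge slides along the complexified boundary. On this surface the Helmholtz operator is a small perturbation of a model that can be inverted by a one-line estimate.

*Contents of the paper:*

0. Introduction.
1. Construction of complex caustics.
2. Coordinates attached to a caustic.
3. Formulation of the problem on a complex contour.
4. The basic estimate.
5. WKB solutions.
6. Grushin problem and the main result.
7. Obstacles of revolution.

## 1. Construction of complex caustics.

The letters $c,C$ denote positive constants that are independent of $\omega,\varepsilon,h$.

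Let $\mathcal S(\psi_-,\psi_+)$ be holomorphic near the real diagonal, antisymmetric, and unchanged when $2\pi$ is added to both variables. Assume that
$$\mathcal S(\psi-\delta,\psi+\delta)=\tfrac13R(\psi)\delta^3+O(\delta^5),\qquad R>0\text{ on }\mathbf R.\tag{1.1}$$
Define $\psi_0(\theta)$ by $R(\psi_0)(\psi_0')^3=c_0^3$ and $\psi_0(0)=0$, where $c_0=\frac1{2\pi}\int_0^{2\pi}R^{1/3}d\psi$. Then $\psi_0(\theta)-\theta$ is periodic.

**Proposition 1.1.** *For $\omega\in\mathcal W$ there is a function $\Psi=\psi_0+O(\omega^2)$, holomorphic in $\omega$ and in a fixed strip, with $\Psi(\theta)-\theta$ periodic, such that*
$$\partial_2\mathcal S(\Psi(\theta-\omega),\Psi(\theta))+\partial_1\mathcal S(\Psi(\theta),\Psi(\theta+\omega))=0.\tag{1.2}$$
*If $\mathcal S(-\psi_+,-\psi_-)=\mathcal S(\psi_-,\psi_+)$, then $\Psi$ is odd. The construction extends holomorphically to small complex perturbations of $\mathcal S$ of the same form.*

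**Proof.** After the change of variable $\psi=\psi_0(x)$ and multiplication of $\mathcal S$ by a constant, we have
$$\mathcal S(x-\omega q/2,\,x+\omega q/2)=\omega^3\mathcal G(x,q),\qquad\mathcal G=q^3/3+\omega^2\mathcal G_1,$$
with $\mathcal G_1$ uniformly bounded and holomorphic for $x$ in a strip and $q$ near $1$. Put
$$\nabla f(\theta)=\frac{f(\theta+\omega/2)-f(\theta-\omega/2)}\omega,\qquad Mf(\theta)=\frac{f(\theta+\omega/2)+f(\theta-\omega/2)}2 .$$
Then (1.2) becomes
$$\nabla\mathcal G_q-M\mathcal G_x=0,\tag{1.3}$$
where $\mathcal G_q,\mathcal G_x$ are evaluated at $(M\Psi,\nabla\Psi)$.

On periodic functions of mean zero, $\nabla^{-1}$ and $\mathcal K=M\nabla^{-1}$ are Fourier multipliers. Since $|\operatorname{Im}\omega|\ge|\omega|/2$, their symbols satisfy, for $j\neq0$,
$$\Big|\frac{\omega}{2\sin(j\omega/2)}\Big|\le Ce^{-|j||\operatorname{Im}\omega|/2},\qquad\Big|\frac\omega2\cot(j\omega/2)\Big|\le C.\tag{1.4}$$
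This is the absence of small divisors.

Let $\Pi$ remove the mean value. We seek $\Psi=\theta+\nabla^{-1}w$ with $w=\Pi w$, so that $M\Psi=\theta+\mathcal Kw$ and $\nabla\Psi=1+w$. We first solve $\Pi\mathcal G_q=\mathcal K\Pi\mathcal G_x$. This equation has the form
$$w=-\tfrac12\Pi(w^2)+\omega^2\mathcal N(w).$$
Consider the Banach algebra with norm $\sum|\hat w_j|e^{c|j|}$. By (1.4) and Taylor expansion of $\mathcal G_1$, the map $\mathcal N$ is holomorphic and uniformly bounded on a fixed small ball. The contraction principle gives a solution $w=O(\omega^2)$, holomorphic in the parameters. Under the symmetry assumption, the iteration preserves the even functions, so $\Psi$ is odd.

Applying $\nabla$, we find that the left side of (1.3) is a constant. Multiply it by $\Psi'$, integrate over a period and shift the contours. The result is $-\int\frac d{d\theta}\mathcal G(M\Psi,\nabla\Psi)\,d\theta=0$. Hence the constant vanishes. #

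**Proof of Theorem 0.1.** With $\psi_\pm=\psi\pm\delta$, take
$$\mathcal S=\int_{\psi_-}^{\psi_+}H-2H(\psi)\sin\delta .$$
It satisfies (1.1) with $R=H+H''$, and $c_0$ agrees with (0.1). Differentiation gives
$$\gamma(\psi)\cdot e(\psi_+)=H(\psi_+)-\partial_2\mathcal S,\qquad\gamma(\psi)\cdot e(\psi_-)=H(\psi_-)+\partial_1\mathcal S.$$
By (1.2), the two conditions in (0.2) therefore define the same function $G$. Since $\delta=\frac\omega2c_0R^{-1/3}+O(\omega^2)$ and $\partial_2\mathcal S=\frac12R\delta^2+O(\delta^3)$, we get
$$G=H-\tfrac18c_0^2R^{1/3}\omega^2+O(\omega^3).$$
The same two identities show that $Q=\int_{\psi_-}^{\psi_+}(H-G)-\mathcal S$ has derivative zero in $\theta$. Now (0.4) follows. #

## 2. Coordinates attached to a caustic.

For $\psi$ near $\mathbf R$ and small complex $\delta$, let $x(\psi,\delta)\in\mathbf C^2$ be the intersection of the two lines $x\cdot e(\psi_\pm)=G_\pm$, where $\psi_\pm=\psi\pm\delta$ and $G_\pm=G(\psi_\pm)$. Thus
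$$x=\frac{G_++G_-}{2\cos\delta}\,e(\psi)+\frac{G_+-G_-}{2\sin\delta}\,e'(\psi),$$
which is even in $\delta$. Put
$$\Phi_\pm=x\cdot e'(\psi_\pm)+\int_0^{\psi_\pm}G.$$
The terms in $d\psi_\pm$ cancel, so $d\Phi_\pm=e'(\psi_\pm)\cdot dx$.

Define $\vartheta$, $\tau$ and $\zeta$ by
$$\Phi_\pm=\vartheta\mp\tfrac23\tau^3,\qquad\zeta=\tau^2.$$
We have
$$\tfrac43\tau^3=(G_++G_-)\tan\delta-\int_{\psi_-}^{\psi_+}G=\tfrac23(G+G'')\delta^3+O(\delta^5).\tag{2.1}$$
So we may take $\tau=((G+G'')/2)^{1/3}\delta+O(\delta^3)$, which is odd in $\delta$. The function $\vartheta$ is even in $\delta$, and $\partial_\psi\vartheta=G+G''$ for $\delta=0$.

Hence $(\psi,\delta)\mapsto(\vartheta,\tau)$ is biholomorphic near $\mathbf R\times\{0\}$, and $x=X(\vartheta,\zeta)$ with $X$ holomorphic and $\ell$-periodic in $\vartheta$. The construction depends holomorphically on $G$. We denote by $X_0$ the map obtained from $G=H$, and we measure the arc length $s$ so that $X_0(s,0)$ is the boundary point with parameter $s$.

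**Proposition 2.1.** *In a fixed neighborhood of $[0,2\pi]\times\{0\}$ we have $X=X_0+O(\omega^2)$, and*
$$dx\cdot dx=W\,(d\vartheta^2+a^{-1}d\zeta^2),\qquad W=1+a\zeta,\tag{2.2}$$
*with $a$ holomorphic and $a=(2\kappa)^{2/3}+O(|\zeta|+|\omega|^2)$. There is a constant $\tau_0\sim2^{-4/3}c_0\omega$ with $\frac43\tau_0^3=Q$ such that $X$ maps the line $\zeta=\tau_0^2$ into the complexified boundary.*

**Proof.** The formula for $d\Phi_\pm$ gives
$$d\vartheta=\cos\delta\;e'(\psi)\cdot dx,\qquad\tau\,d\zeta=\sin\delta\;e(\psi)\cdot dx.\tag{2.3}$$
This is (2.2) with $a=\zeta^{-1}\tan^2\delta$.

When $\psi_\pm=\Psi(\theta\pm\omega/2)$, (0.2) gives $x=\gamma(\psi)$. Then (2.1) and (0.3) give $\frac43\tau^3=Q$. As $\theta$ varies, $\vartheta$ covers an open set, and the last assertion follows by analytic continuation. #

The operator $a^{-1/4}W\Delta\,a^{1/4}$ is formally symmetric for $d\vartheta\,d\zeta$, and its principal part is $\partial_\vartheta^2+a\partial_\zeta^2$. Consequently
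$$a^{-1/4}W(\Delta+\lambda^2)a^{1/4}=\partial_\vartheta^2+\lambda^2+\partial_\zeta a\partial_\zeta+\lambda^2a\zeta+q_0,\tag{2.4}$$
where $q_0$ is a uniformly bounded holomorphic function that does not depend on $\lambda$.

## 3. Formulation of the problem on a complex contour.

We use normal coordinates $(s,\nu)$, where $\nu$ is the distance to $\mathcal O$. The metric is $J^2ds^2+d\nu^2$ with $J=1+\kappa(s)\nu$, and it extends holomorphically.

A *contour* is a map $Z$ from $(s,Y)\in\mathbf R/2\pi\mathbf Z\times[0,\infty[$ to complex values of these coordinates. We require that $dZ$ be invertible and that $\nu=0$ when $Y=0$. Let $\Delta_Z$ be the pull-back of the holomorphic Laplacian. We identify the parameter space with $\mathbf R^2\setminus\mathcal O$ and give $\Delta_Z$ the domain $H^2\cap H^1_0$. By Green's formula, $\Delta_Z$ is symmetric for the bilinear form
$$\langle u,v\rangle_0=\int uv\;Z^*(dx_1\wedge dx_2).$$

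We recall the method of complex scaling up to the boundary, valid in any dimension ([SjZw2], [HaLe]; see [Ji1] for a summary). There are $\alpha_1>0$ and a smooth function $g(Y)$ such that:

- $g(Y)=e^{i\pi/3}Y$ near $0$, and $g'=e^{i\alpha_1}$ for large $Y$;
- $g'\ne0$, and $c\le\arg g,\ \arg g'\le\pi/3$;
- for $Z^b(s,Y)=(s,g(Y))$, the operator $-\Delta_{Z^b}$ has discrete spectrum in $\Omega=\mathbf C\setminus e^{-2i\alpha_1}[0,\infty[$;
- its eigenvalues $\lambda^2$ with $-\alpha_1<\arg\lambda<0$ are the squares of the resonances, with the same multiplicities.

We also need to move the edge of the contour.

**Lemma 3.1.** *Let $Z=Z^b+f$, where $f$ is smooth, supported near $Y=0$ and small in $C^1$, and the $\nu$-component of $f$ vanishes for $Y=0$. Then $-\Delta_Z-z$ is Fredholm of index $0$ for $z\in\Omega$. The eigenvalues of $-\Delta_Z$ in $\Omega$ are those of $-\Delta_{Z^b}$, with the same algebraic multiplicities.*

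**Proof.** Let $Z_w=Z^b+wf$ and $A_w=-\Delta_{Z_w}$, for $0\le w\le1$. The principal symbol satisfies $\operatorname{Re}(e^{i\pi/3}p_w)\ge c|\xi|^2$. So the $A_w$ form an analytic family of sectorial operators with a common domain. They agree outside a compact set, so their resolvents differ by compact operators. This gives the Fredholm property and the discreteness of the spectrum in $\Omega$.

Let $V=(dZ_w)^{-1}f$. It is a compactly supported complex vector field, tangent to the boundary. For holomorphic $U$ we have
$$\partial_w(U\circ Z_w)=V(U\circ Z_w),\qquad A_w(U\circ Z_w)=(-\Delta U)\circ Z_w .$$
Such functions have arbitrary jets at a point. Hence $\partial_wA_w=[V,A_w]$ as differential operators.

Let $\Pi_w$ be the Riesz projection for a small circle in $\Omega$ that avoids the spectrum. Its range consists of smooth functions in the domain, and $V$ maps these into the domain. For $j\ge1$ we therefore get
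$$\partial_w\operatorname{tr}(A_w^j\Pi_w)=j\operatorname{tr}\big(A_w^{j-1}[\Pi_wV\Pi_w,A_w]\big)=0.$$
So the eigenvalues inside the circle do not move. The multiplicity of any given $z\in\Omega$ is thus locally constant in $w$, and hence constant. #

Now take $\omega=\omega(\varepsilon)$ and $\Lambda=\Lambda(\varepsilon)$. Then $\ell=2\pi/\Lambda$ and $\tau_0^2=-e^{i\pi/3}\Lambda^{-2/3}\varepsilon$. Put
$$\vartheta=t/\Lambda,\qquad\zeta=e^{i\pi/3}\Lambda^{-2/3}(y-\varepsilon),\tag{3.1}$$
with $t\in\mathbf R/2\pi\mathbf Z$ and $y\ge0$ small. Let $Z_\varepsilon(t,y)$ be the point $X(\vartheta,\zeta)$, written in normal coordinates.

By Proposition 2.1, $\nu=0$ when $y=0$. By (2.3),
$$Z_\varepsilon(t,y)=\big(t,\ e^{i\pi/3}(2\kappa(t))^{-1/3}y\big)+O(y^2)+O(\varepsilon).$$
The first remainder is independent of $\varepsilon$, and the second is $O(\varepsilon)$ in $C^\infty$.

Identify $(s,Y)$ with $(t,(2\kappa(t))^{-1/3}y)$. Let $\chi$ be a cut-off that equals $1$ on $[0,1]$ and $0$ on $[2,\infty[$. Define
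$$Z=Z^b+f,\qquad f=\chi(y/y_0)\,(Z_\varepsilon-Z^b).$$
Here $y_0$ is a small constant, to be fixed first, and $0<\varepsilon\le\varepsilon_0\le y_0^2$. Then
$$f,\ \partial_sf=O(y_0^2),\qquad\partial_Yf=O(y_0),\tag{3.2}$$
so Lemma 3.1 applies.

For small $h>0$, put
$$P=-h^2\Lambda^{-2}\Delta_Z .$$
Then $z$ near $1$ is an eigenvalue of $P$ exactly when $h^{-1}\Lambda z^{1/2}$ is a resonance.

In the region $y\le y_0$, (2.4) and (3.1) give
$$a^{-1/4}W(P-1)a^{1/4}=\mathcal P:=T+hD_y\,\beta\,hD_y+\beta(y-\varepsilon)+h^2q_1.\tag{3.3}$$
Here $q_1=O(1)$, and
$$T=(hD_t)^2-1,\qquad\beta=e^{-2\pi i/3}\Lambda^{-2/3}a=e^{-2\pi i/3}b_0(t)+O(y+\varepsilon),$$
with $b_0=(2\kappa)^{2/3}>0$.

## 4. The basic estimate.

Let $L=(hD_y)^2+y-\varepsilon$ on $[0,\infty[$, with the Dirichlet condition. It is self-adjoint, with eigenvalues $h^{2/3}\mu_k-\varepsilon$. The model operator is $T+e^{-2\pi i/3}b_0L$.

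**Lemma 4.1.** *We have $\|Tv\|+\|Lv\|\le C\|(T+e^{-2\pi i/3}b_0L)v\|$.*

**Proof.** Expand $v$ in the eigenfunctions of $L$. This reduces us to $A=T+e^{-2\pi i/3}\mu b_0$, with $\mu$ real, acting in $t$. Then $|\operatorname{Im}(Av|v)|\ge c|\mu|\|v\|^2$. Hence $|\mu|\|v\|\le C\|Av\|$, and then $\|Tv\|\le C\|Av\|$. #

Choose cut-offs $\chi_0,\chi_1$ as follows. The function $\chi_0$ is supported in $y<y_0$ and equals $1$ for $y\le3y_0/4$. The function $\chi_1$ is supported in $y>y_0/2$ and equals $1$ for $y\ge2y_0/3$. Write
$$\mathcal Ju=\chi_0a^{-1/4}u,\qquad\delta_*=\varepsilon^{1/2}+h^{1/2}.$$
We have $\|u\|\le C(\|\mathcal Ju\|+\|\chi_1u\|)$.

**Proposition 4.2.** *If $y_0$ is small, and then $\varepsilon_0$ and $h$ are small, we have for $u$ in the domain of $P$:*
$$\|T\mathcal Ju\|+\|L\mathcal Ju\|+h\|\chi_1u\|\le C\|(P-1)u\|+Ch\delta_*\|u\|.\tag{4.1}$$

**Proof.** We first treat the region $y\ge y_0/2$. Let $(\sigma,\eta)$ be dual to $(s,Y)$. The principal symbol of $-\Delta_{Z^b}$ is
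$$p^b=(1+\kappa g)^{-2}\sigma^2+(g')^{-2}\eta^2 .$$
For bounded $Y$ it satisfies $-\operatorname{Im}p^b\ge c(Y\sigma^2+\eta^2)$. For large $Y$ we have $-\operatorname{Im}p^b\ge c|\xi|^2$, where $|\xi|$ is the Euclidean norm of the covector.

By (3.2), passing from $Z^b$ to $Z$ changes the symbol only on the support of $f$, and there by
$$O(y_0^2\sigma^2+y_0|\sigma\eta|+y_0\eta^2)=O(y_0^{1/2})(y_0\sigma^2+\eta^2).$$
Fix $y_0$ small. For small $\varepsilon_0$, the semiclassical symbol $p$ of $P$ then satisfies $-\operatorname{Im}p\ge c|\xi|^2$ and $|p|\le C|\xi|^2$ in $y\ge y_0/2$. So for a small fixed $\alpha'>0$,
$$\operatorname{Re}\big(e^{i(\pi/2+\alpha')}(p-1)\big)\ge c(1+|\xi|^2)\tag{4.2}$$
in that region. Integrating by parts in $((P-1)u|\chi_1^2u)$, we obtain
$$\|\chi_1u\|+\|\chi_1h\nabla u\|\le C\|(P-1)u\|+Ch\|u\|.\tag{4.3}$$

Now let $v=\mathcal Ju$. The commutator of $P$ with $\chi_0$ is supported where $\chi_1=1$. So (3.3) and (4.3) give
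$$\|\mathcal Pv\|\le C\|(P-1)u\|+Ch^2\|u\|.$$
Moreover,
$$\mathcal P-(T+e^{-2\pi i/3}b_0L)=O(y_0)L+O(h)\,hD_y+O(h^2).$$
In Lemma 4.1 the first term on the right can be absorbed, since $y_0$ is small. For the second, use $\|hD_yv\|^2\le(Lv|v)+\varepsilon\|v\|^2$. It gives
$$h\|hD_yv\|\le h^{1/2}\|Lv\|+h\delta_*\|v\|.$$
Together with (4.3), this proves (4.1). #

## 5. WKB solutions.

In this section $h=1/m$ and $\varepsilon=\varepsilon_{m,k}=h^{2/3}\mu_k\le\varepsilon_0$. In particular $\delta_*=O(\varepsilon^{1/2})$.

Let $\phi(y)$ be the real normalized function in the kernel of $L$, and put $\phi_1=h\phi'$. From $(L\phi|\phi)=0$ we get
$$\|\phi_1\|^2+\|y^{1/2}\phi\|^2=\varepsilon.\tag{5.1}$$
Being an Airy function, $\phi$ is $O(h^\infty)$ with all its derivatives for $y\ge y_0/4$. The joint kernel of $T$ and $L$ is spanned by $f_\pm=(2\pi)^{-1/2}e^{\pm it/h}\phi$.

**Proposition 5.1.** *There are bounded functions $z_j(\varepsilon)$, $j\ge2$, with the following property. For every $N\ge 2$ there are $u_\pm$ in the domain of $P$, supported in $y<y_0/2$, such that*
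$$(P-z^{(N)})u_\pm=O(h^{N+1}),\qquad z^{(N)}=1+\sum_{j=2}^Nz_j(\varepsilon)h^j,$$
$$\mathcal Ju_\pm=f_\pm+O(\varepsilon^{1/2})+O_N(h).$$

**Proof.** We solve $(\mathcal P-(z-1)W)v=0$ asymptotically, with
$$v=e^{it/h}(A\phi+B\phi_1),\qquad B|_{y=0}=0 .$$
The condition on $B$ makes $v$ satisfy the Dirichlet condition.

*The transport operator.* Put $\varrho=e^{-i\pi/6}\Lambda^{1/3}\tau$, so that $\varrho^2=y-\varepsilon$. We encode the pair $(A,B)$ by the single function $\mathcal A=A+\varrho B$ of $(\vartheta,\tau)$. The boundary condition becomes
$$\mathcal A(\vartheta,\tau_0)=\mathcal A(\vartheta,-\tau_0).\tag{5.2}$$

We have $h\phi'=\phi_1$ and $h\phi_1'=\varrho^2\phi$. So $h\partial_y$ acts on $\mathcal A$ as $\varrho+h\mathcal D$, where $\mathcal D(A+\varrho B)=A_y+\varrho B_y$. One checks that $\varrho\mathcal D+\mathcal D\varrho=\partial_\varrho$. Hence $\mathcal P$ acts as $-h\mathcal T+h^2\mathcal R$, where $\mathcal R=-\partial_t^2-\mathcal D\beta\mathcal D+q_1$ and
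$$\mathcal T=2i\partial_t+\beta\partial_\varrho+\tfrac12\partial_\varrho\beta=\frac{2i}\Lambda\Big(\mathcal V-\tfrac14a_\tau\Big),\qquad\mathcal V=\partial_\vartheta-\frac a2\partial_\tau.$$
In the first expression, $\partial_\varrho\beta$ denotes the derivative of $\beta$.

By (2.2), $\mathcal V$ is $W$ times the gradient of $\Phi_+$. It therefore points along the lines $\psi_+=\text{const}$.

Use the coordinates $\Theta_\pm=\Psi^{-1}(\psi_\pm)$ on the domain
$$D_c=\{|\operatorname{Im}\Theta_\pm|<c,\ |\Theta_+-\Theta_-|<c\}.$$
In these coordinates:

- the map $\tau\mapsto-\tau$ exchanges $\Theta_+$ and $\Theta_-$;
- the line $\tau=\tau_0$ is $\Theta_+-\Theta_-=\omega$;
- $\mathcal V=\mathfrak v\,\partial_{\Theta_-}$, where $\mathfrak v=2\partial_\vartheta\Theta_+$ for $\tau=0$, which is close to a positive function.

We take $y_0$ so small that the set $0\le y\le y_0$ lies under $D_{c/2}$.

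*The leading term.* Since $\mathcal V\Theta_+=0$, we have $\partial_\tau\Theta_+=2a^{-1}\partial_\vartheta\Theta_+$. It follows that
$$\mathcal A_0=\text{const}\cdot(a^{-1}\partial_\vartheta\Theta_+)^{1/2}$$
solves $\mathcal T\mathcal A_0=0$. It satisfies (5.2), because $a$ is even in $\tau$ and $\Theta_+(\vartheta,\tau_0)-\Theta_+(\vartheta,-\tau_0)=\omega$.

For $\tau=0$ and $G=H$, both $a$ and $\partial_\vartheta\Theta_+$ are constant multiples of $\kappa^{2/3}$. We may thus normalize so that $\mathcal A_0=1+O(|\tau|+\varepsilon)$. Then $A_0=1+O(y+\varepsilon)$ and $B_0=O(1)$.

*The higher terms.* Write $\mathcal A\sim\mathcal A_0(1+hF_1+h^2F_2+\cdots)$. We must solve successively
$$\frac{2i}\Lambda\mathcal VF_j=U_j-z_{j+1}W,$$
with $F_j$ periodic and satisfying (5.2). Here $U_j$ is determined by the earlier steps. Take
$$F_j=\varphi_j(\Theta_+)+\frac\Lambda{2i}\int_{\Theta_+}^{\Theta_-}\mathfrak v^{-1}(U_j-z_{j+1}W)(\Theta_+,\Theta)\,d\Theta .$$
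Condition (5.2) then takes the form
$$\nabla\varphi_j=\tilde U_j-z_{j+1}\tilde W,\tag{5.3}$$
with $\nabla$ as in Section 1.

The integrals in (5.2) are over segments of length $|\omega|$. So $\tilde U_j$ and $\tilde W$ are uniformly bounded, periodic and holomorphic for $|\operatorname{Im}\theta|<c-|\operatorname{Im}\omega|/2$. Also, $\tilde W$ is a fixed non-zero multiple of $\mathfrak v^{-1}$, up to $O(\omega)$, so its mean is bounded away from $0$.

Choose $z_{j+1}$ so that the right side of (5.3) has mean zero. By (1.4), (5.3) then has a solution that is uniformly bounded in every strip $|\operatorname{Im}\theta|\le c'<c$. Each step thus costs an arbitrarily small amount of the domain, and all the $F_j$ are uniformly bounded on $D_{c/2}$.

Truncate the series, cut off in $y$, and multiply by $(2\pi)^{-1/2}a^{1/4}$. This gives $u_+$, and (5.1) gives the estimate for $\mathcal Ju_+-f_+$.

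Replacing $h$ by $-h$ gives $u_-$, with $z^{(N)}(-h)$ in place of $z^{(N)}(h)$. In $y\le y_0$ we have
$$\langle u,u'\rangle_0=\text{const}\cdot\int W\,(a^{-1/4}u)(a^{-1/4}u')\,dt\,dy,$$
where the constant has modulus close to $1$. Hence
$$|\langle u_+,u_-\rangle_0|\ge c,\qquad\langle u_\pm,u_\pm\rangle_0=O(\varepsilon^{1/2})+O_N(h).\tag{5.4}$$
Since $P$ is symmetric for $\langle\cdot,\cdot\rangle_0$, it follows that $z^{(N)}(-h)=z^{(N)}(h)+O(h^{N+1})$. #

## 6. Grushin problem and the main result.

**Proof of Theorem 0.2, part 1.** We keep $h=1/m$ and $\varepsilon=\varepsilon_{m,k}$. We fix $N$ and take $h$ small depending on $N$.

For $|j|\ne m$ we have $|h^2j^2-1|\ge h$. For $i\neq k$ we have $h^{2/3}|\mu_i-\mu_k|\ge ch\varepsilon^{-1/2}$. So, apart from the joint kernel, the joint spectrum of $(T,L)$ is at distance $\ge ch$ from the origin.

Define
$$R_+u=\big((\mathcal Ju|f_+),(\mathcal Ju|f_-)\big)\in\mathbf C^2,\qquad R_-b=b_+u_++b_-u_-,\quad b\in\mathbf C^2.$$
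By the spectral gap and (4.1),
$$h\|u\|\le C\|(P-1)u\|+Ch|R_+u|,\tag{6.1}$$
once $\delta_*$ is small.

Consider the Grushin problem
$$(P-z)u+R_-b=F,\qquad R_+u=g.\tag{6.2}$$
Pair the first equation with $u_\pm$ in the form $\langle\cdot,\cdot\rangle_0$. By the symmetry of $P$, Proposition 5.1 and (5.4), we get
$$|b|\le C\|F\|+C(|z-1|+O_N(h^2))\|u\|.$$
Insert this in (6.1). If $|z-1|\le c_1h$, with $c_1$ small and independent of $N$, we obtain
$$h\|u\|+|b|\le C(\|F\|+h|g|).\tag{6.3}$$
The problem has index $0$ by Lemma 3.1, so it is uniquely solvable.

For $F=0$, write $b=E_{-+}(z)g$. The eigenvalues of $P$ in the disc $|z-1|<c_1h$ are the zeros of $\det E_{-+}$, with the same multiplicities [SjZw4].

Now take $u=R_-b'$ and $b=(z-z^{(N)})b'$. These solve (6.2) with $F=O(h^{N+1})|b'|$ and $g=\mathcal Mb'$, where $\mathcal M=R_+R_-$ is close to the identity. By (6.3),
$$E_{-+}(z)\,\mathcal M=(z-z^{(N)})\,\mathrm{Id}+O(h^{N+1}).$$
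Rouché's theorem shows that there are exactly two zeros, and that both equal $z^{(N)}+O(h^{N+1})$. Since $\lambda=m\Lambda z^{1/2}$, this gives part 1 with $c\le c_1/3$. #

**Proof of Theorem 0.2, part 2.** Let $m$ vary over the positive reals. By (0.5), the map $(m,m\varepsilon)\mapsto m\Lambda(\varepsilon)$ has a differential close to a constant invertible one on the cone $0<\varepsilon\le\varepsilon_0$. It is therefore bi-Lipschitz. The points $(m,\mu_km^{1/3})$ with integer $m$ are uniformly separated in this cone. So the discs are disjoint if $c$ is small.

Next, $\arg\Lambda$ is strictly decreasing. So a resonance with $-\alpha_0\le\arg\lambda<0$ can be written $\lambda=h^{-1}\Lambda(\varepsilon)$, with $h>0$ and $0<\varepsilon\le C\alpha_0$. Form $P$ with these values of $h$ and $\varepsilon$. Then $(P-1)u=0$ for some $u\neq0$.

Let $D$ be the distance from the origin to the joint spectrum of $(T,L)$. By (4.1), $\min(D,h)\le Ch\delta_*$. If $\alpha_0$ and $1/r_0$ are small, it follows that there are integers $m,k$ with
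$$|h^2m^2-1|+|h^{2/3}\mu_k-\varepsilon|\le Ch\delta_*.$$
Then $|m-h^{-1}|\le C\delta_*$ and $|\varepsilon_{m,k}-\varepsilon|\le Ch\delta_*$. Hence $|\lambda-m\Lambda(\varepsilon_{m,k})|\le C\delta_*<c$. #

**Proof of Corollary 0.3.** Put $\varsigma=\frac2{3\pi}\varepsilon^{3/2}$. For $\varepsilon=\varepsilon_{m,k}$ we have $m\varsigma=k+O(1)$.

Up to $O(r)$, the number $N(r,\alpha)$ is therefore twice the number of integer points $(m,k)$ in the domain
$$0<k/m=\varsigma\le\varsigma(\varepsilon(\alpha)),\qquad 0<m\le r/|\Lambda|.$$
This is the dilate by $r$ of a fixed domain with rectifiable boundary. Its area is $\frac{r^2}2\int|\Lambda|^{-2}d\varsigma$, and $d\varsigma=\pi^{-1}\varepsilon^{1/2}d\varepsilon$. This gives (0.7).

The last statement follows from $\alpha\sim2^{-4/3}\sqrt3\,c_0\,\varepsilon(\alpha)$. #

## 7. Obstacles of revolution.

Let $\rho$ be the distance to the axis, and let $Y_l$ be a spherical harmonic of degree $l$. On functions $\rho^{1-n/2}u(\rho,x_n)Y_l$, the operator $-h^2\Delta$ becomes
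$$P=-h^2\Delta_{\mathbf R^2}+\rho^{-2}.$$
In normal coordinates along the meridian curve, its symbol is
$$p=(1+\kappa\nu)^{-2}\sigma^2+\eta^2+\rho_0(s)^{-2}(1+\kappa_2\nu)^{-2}.$$
Here $\kappa,\kappa_2>0$ are the principal curvatures, $\rho_0$ is strictly concave, and $\eta$ is now dual to $\nu$. The energy $z$ varies in a small complex neighborhood of a slightly larger interval than $K$.

The new feature is that the glancing rays oscillate between two turning points. The circle in $t$ will be replaced by a harmonic oscillator.

### The invariant curve.

Let $(\varphi,I)$ be action-angle variables in which $\sigma^2+\rho_0^{-2}=\mathcal E(I)$, with $\mathcal E'>0$. We choose them so that $s$ is even and $\sigma$ is odd in $\varphi$. Put $I_*=\mathcal E^{-1}(z)$.

On the glancing curve $\nu=\eta=0$, $I=I_*$, the Hamilton flow satisfies
$$\dot\varphi=\mathcal E',\qquad\dot\eta=k(\varphi):=2\kappa\sigma^2+2\kappa_2\rho_0^{-2},$$
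and $k>0$ for real $z$. Also $\dot\nu=2\eta$.

A nearby complex trajectory in $p=z$ therefore meets $\nu=0$ at two points $(\varphi_\pm,I_\pm,\eta_\pm)$. We can use $\varphi_\pm=\varphi\pm\delta$ as parameters, and then
$$\eta_\pm=\pm k\delta/\mathcal E'+O(\delta^2),\qquad\mathcal E(I_\pm)=z-\eta_\pm^2 .$$
The form $(I_*-I_+)d\varphi_+-(I_*-I_-)d\varphi_-$ is closed, because the two points lie on the same trajectory. It vanishes on the diagonal. Let $\mathcal S$ be its primitive that vanishes there.

Then $\mathcal S$ is antisymmetric and satisfies (1.1) with $R=2k^2/(\mathcal E')^3$. The time reversal $\iota:(x,\xi)\mapsto(x,-\xi)$ gives the additional symmetry in Proposition 1.1. Let $\Psi$ be the odd solution found there.

Let $\mathbf L$ be the union of the trajectories with $\varphi_\pm=\Psi(\theta\pm\omega/2)$. It is a complex Lagrangian surface in $p=z$, invariant under $\iota$. It meets $\nu=0$ in two curves. By (1.2), these curves have the same $(s,\sigma)$ and opposite $\eta$.

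As $\omega\to0$, $\mathbf L$ converges to the flow-out of the glancing curve, which we call the case $\omega=0$. Since $\dot\eta\ne0$, we can use $(\varphi,\eta)$ as coordinates on $\mathbf L$, in a fixed domain. For $\omega=0$,
$$\nu=\eta^2/k(\varphi)+O(\eta^3),\qquad I=I_*+O(\eta^2).\tag{7.1}$$
Let $\pi:\mathbf L\to\mathbf C^2$ be the projection to $(s,\nu)$.

**Lemma 7.1.** *In a fixed smaller domain, $\mathbf L$ has coordinates $(\tilde\varphi,\tilde\eta)$ in which $\iota$ changes both signs and*
$$\pi=\Pi(\cos\tilde\varphi,\tilde\eta^2),$$
*with $\Pi$ biholomorphic. These coordinates depend holomorphically on $(z,\omega)$ and converge as $\omega\to0$.*

**Proof.** Put $\eta=\delta_0\hat\eta$ and $\nu=\delta_0^2\hat\nu$. Take $\delta_0$ small, and then $\omega$ small. By (7.1), $\pi$ is then as close as we wish to
$$\hat\pi=\big(s(\varphi,I_*),\ \hat\eta^2/k(\varphi)\big).$$
This map is a biholomorphic function of $(\cos\varphi,\hat\eta^2)$.

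Let $\mathcal U=\{\varphi\in\mathbf C/2\pi\mathbf Z,\ |\operatorname{Im}\varphi|<c,\ |\hat\eta|<1\}$. Near $\partial\mathcal U$ we construct a map $j$, close to $\hat\jmath(\varphi,\hat\eta)=(\varphi,-\hat\eta)$, such that $\pi j=\pi$. There are three kinds of points.

- If $\hat\eta\ne0$ and $\sin\varphi\neq0$, we use the inverse function theorem.
- If $\hat\eta=0$, then $\sin\varphi\ne0$ and $\hat\pi$ has a fold. Folds are stable, so $\pi$ has a fold nearby, and we let $j$ be its involution.
- If $\sin\varphi=0$, then $\hat\eta\neq0$ and there is again a fold. We let $j$ be its involution composed with $\iota$.

These definitions agree on overlaps, by the local uniqueness in the first case.

The set $\mathcal U$ is the product of an annulus and a disc. By Hartogs' theorem, $j-\hat\jmath$ extends holomorphically to $\mathcal U$, and it is small by the maximum principle. By analytic continuation, $\pi j=\pi$, $j^2=1$ and $j\iota=\iota j$.

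Put $\tilde\varphi=\frac12(\varphi+\varphi\circ j)$ and $\tilde\eta=\frac12(\eta-\eta\circ j)$. Then $j$ and $\iota$ generate the sign changes of these two coordinates. So $\pi$ is a function of $(\cos\tilde\varphi,\tilde\eta^2)$. After the scaling, this function is close to the one given by $\hat\pi$, and is therefore biholomorphic. The dependence on the parameters follows from the uniqueness of $j$. #

### The coordinates.

The covector $\xi$ is odd under $\iota$. On $\mathbf L$ we can therefore write
$$\xi\cdot dx=\sin\tilde\varphi\;\xi_1+\tilde\eta\,\xi_2,$$
where $\xi_1,\xi_2$ are holomorphic 1-forms on the base. Both terms are closed, since they are the even and odd parts under $j$. For $\omega=0$, (7.1) gives $\xi_1=(\sigma/\sin\varphi)\,ds$ and $\xi_2=d\nu$ on the boundary. We shrink the domain as needed.

Let $S_2$ be the primitive of $\tilde\eta\,\xi_2$ that vanishes for $\tilde\eta=0$. Then $\partial_{\tilde\eta}S_2$ is $\tilde\eta^2$ times a non-vanishing function on the base. Hence $S_2=\frac23\zeta^{3/2}$, where $\zeta$ is a function on the base and $\zeta/\tilde\eta^2\neq0$.

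Let $S_1$ be the primitive of $\sin\tilde\varphi\;\xi_1$ that vanishes for $\tilde\varphi=0$. Let $\pi E$ be its period. Then $S_1=\pi E/2$ for $\tilde\varphi=\pi$, and $\partial_{\tilde\varphi}S_1$ is $\sin^2\tilde\varphi$ times a non-vanishing function. That function is positive on the real glancing curve.

The equation $S_1=E\int_0^{\hat\varphi}\sin^2$ now defines a holomorphic coordinate $\hat\varphi$, odd in $\tilde\varphi$ and even in $\tilde\eta$. Indeed, near $0$ and $\pi$ both sides have the same critical value, of the same order, and one takes cube roots. Put $t=-\sqrt E\cos\hat\varphi$.

Then $(t,\zeta)$ are coordinates on the base near $[-\sqrt E,\sqrt E]\times\{0\}$, and
$$\xi\cdot dx=\pm\sqrt{E-t^2}\,dt\pm\sqrt\zeta\,d\zeta .$$
The equation $p=z$ holds for all choices of signs. Consequently
$$dx\cdot dx=W(dt^2+a^{-1}d\zeta^2),\qquad W(z-\rho^{-2})=E-t^2+a\zeta .\tag{7.2}$$
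For $\omega=0$ and real $z$, the functions $W$ and $a$ are positive on the real domain.

The involution $j$ exchanges the two curves in $\mathbf L\cap\{\nu=0\}$. This is clear where $\sin\varphi\neq0$, and follows elsewhere by continuity. Since these curves have the same $(s,\sigma)$, the form $dS_2$ vanishes along them. So $\zeta$ equals a constant $\zeta_0$ on the boundary.

On these curves we have $\eta^2=\zeta_0\nabla\zeta\cdot\nabla\zeta$ and $\pi E=\oint I\,d\varphi$. Therefore
$$\zeta_0=c_1(z)\omega^2(1+o(1)),\qquad E=2\mathcal E^{-1}(z)-c_2(z)\omega^2+O(\omega^3),$$
where $c_1,c_2>0$ for real $z$.

We impose $\zeta_0=e^{-2\pi i/3}\varepsilon$ with $\varepsilon>0$, and we require $E$ to be real. Solving for $(z,\omega)$ gives
$$z(E,\varepsilon)=\mathcal E(E/2)+c_3(E)e^{-2\pi i/3}\varepsilon+o(\varepsilon),\qquad c_3>0.\tag{7.3}$$
By the Cauchy inequalities, this expansion can be differentiated. So (7.3) is a $C^1$ diffeomorphism as required in Theorem 0.4.

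### Proof of Theorem 0.4.

Put $z=z(E,\varepsilon)$ and $\zeta=e^{i\pi/3}(y-\varepsilon)$. Let $t$ be real, with $|t|\le\sqrt E+4t_0$ for a small fixed $t_0$.

By the orthogonality in (7.2), this contour agrees with a real reparametrization of $Z^b$ up to $O(y^2)$, plus a term that is $o(1)$ in $C^\infty$ as $\varepsilon\to0$. We glue it to $Z^b$ as in Section 3, with an additional cut-off that equals $1$ for $|t|\le\sqrt E+3t_0$. Then (3.2) holds. Lemma 3.1 applies in $\mathbf R^n$ with the same proof, and on each space of fixed angular dependence.

By (7.2), the operator $a^{-1/4}W(P-z)a^{1/4}$ has the form (3.3), now with
$$T=(hD_t)^2+t^2-E,\qquad\beta=e^{-2\pi i/3}b_0(t)+O(y)+o(1),\qquad b_0>0.$$
Extend $b_0$ to $\mathbf R$ so that it stays between two positive constants. Lemma 4.1 holds unchanged, since it uses only that $T$ is self-adjoint and acts in $t$.

To prove (4.1), let $\chi_0$ also cut off in $t$, between $\sqrt E+2t_0$ and $\sqrt E+3t_0$. We need (4.3) in two regions, which together cover the set where $\chi_0\neq1$. We integrate by parts in $\mathbf R^n$, so the axis causes no difficulty.

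- In $y\ge y_0/2$, the proof of (4.2) is unchanged.
- The second region is the part of a collar of width $O(y_0)$ that lies outside $|t|\le\sqrt E+t_0$. There $\rho_0^{-2}\ge\operatorname{Re}z+c$. So for small $y_0$ we have $\operatorname{Re}(e^{i\pi/3}(p-z))\ge c(\sigma^2+\eta^2+\rho_0^{-2})$, which gives (4.3) in the same way.

Thus (4.1) holds with $P-z$ in place of $P-1$. The joint spectrum of $(T,L)$ is simple and consists of the points
$$\big((2j+1)h-E,\ \mu_kh^{2/3}-\varepsilon\big).$$
As in Section 6, $z$ can be an eigenvalue only if one of these points is $O(h\delta_*)$.

Suppose next that one of these points is the origin. Let $f_0$ be the product of the corresponding real normalized Hermite and Airy functions, and put $u_0=\chi_0a^{1/4}f_0$. By (3.3) and (5.1),
$$(P-z)u_0=O(h\varepsilon^{1/2}).$$
Also $|\langle u_0,u_0\rangle_0|\ge c$, because $W$ is close to a positive function.

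Set up the Grushin problem (6.2) with the single pair $f_0,u_0$, and with spectral parameter $z'$. The proof of (6.3) applies for $|z'-z|\le c_1h$, and it gives
$$E_{-+}(z')=(z'-z)(1+O(h^\infty))+O(h\varepsilon^{1/2}).$$
By Rouché's theorem there is exactly one eigenvalue in that disc, and it equals $z+O(h\varepsilon^{1/2})$. The discs are disjoint for small $c_1$, because (7.3) is bi-Lipschitz.

Finally, fix a small $\alpha>0$. For large $l$ there are at least $c\alpha^{3/2}l^2$ pairs $(j,k)$ with $\varepsilon\le c\alpha$. Each gives a resonance with $|\lambda|\le Cl$ and $-\alpha\le\arg\lambda<0$. The space of spherical harmonics of degree $l$ has dimension at least $cl^{n-3}$. Summing over $r/2C\le l\le r/C$ gives (0.9). #
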